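\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks[2]
\title[Minimal-mass blow-up on flat tori]
{Classification of minimal-mass blow-up for the focusing cubic
Schr\"odinger equation on flat two-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40, 35B44, 35B45}
\keywords{Focusing nonlinear Schr\"odinger equation, critical mass,
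classification of blow-up, infinite-time concentration}
\begin{document}
\begin{abstract}
We study \(H^1\) solutions of the focusing cubic Schr\"odinger equation on
an arbitrary flat two-dimensional torus, at the mass of the Euclidean
ground state \(Q\). At zero momentum and for each energy \(E\ge0\), there
is exactly one solution, up to phase and translations, whose gradient norm
tends to infinity. For \(E<0\) there is none. This solution blows up in
finite time at the pseudoconformal rate if \(E>0\), and in infinite time at
a logarithmic rate if \(E=0\). No symmetry, extra regularity or a priori
rate is assumed. The finite-time classification holds for every momentum,
and the full classification holds whenever an explicit lattice sum is
positive. Moreover, every forward global solution of this mass satisfies
\(\liminf_{t\to\infty}\|\nabla u(t)\|_{L^2}/\log t\le2\|Q\|_{L^2}/L\),
where \(L\) is the length of the shortest closed geodesic, and this bound
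is attained. The main step excludes a transfer of energy to radiation of
unbounded frequency.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let \(\Gamma\subset\R^2\) be a lattice whose shortest nonzero vectors have
length \(L\). We study the equation
\begin{equation}\label{nls}
 i\partial_tu+\Delta u+|u|^2u=0,\qquad x\in\T=\R^2/\Gamma .
\end{equation}
A solution means a maximal \(H^1\) solution, and \(T\le\infty\) is the
right endpoint of its lifespan. It conserves
\[
 M(u)=\int|u|^2,\qquad P(u)=\Im\int\overline u\,\nabla u,\qquad
 E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4 .
\]
Let \(Q\) be the positive radial solution of \(-\Delta Q+Q=Q^3\) on
\(\R^2\), so that \(Q(r)\sim c_Qr^{-1/2}e^{-r}\), and put
\[
 m=\int Q^2=\int|\nabla Q|^2=\frac12\int Q^4,\qquad
 c_0=\frac18\int|y|^2Q^2,\qquad c_1=c_Q\int Q^3e^{y_1}.
\]
Below the mass \(m\), all solutions are bounded in \(H^1\), by the sharp
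inequality of Weinstein \cite{We83} and a partition of unity. To a solution
of mass exactly \(m\) we attach
\[
 \xi=\frac{P(u)}m,\qquad E_0=E(u)-\frac{|P(u)|^2}{2m},\qquad
 \kappa=\sum_{k\in\Gamma,\ |k|=L}\cos(\xi\cdot k).
\]
We call \(E_0\) the reduced energy. At zero momentum, \(E_0=E(u)\) and
\(\kappa>0\).

Chen \cite{Chen} recently found, on the square torus, a solution with
\(M=m\) and \(\xi=E_0=0\) which concentrates at a logarithmic rate as
\(t\to\infty\). Our aim is to place it in a classification of minimal-mass
blow-up. We first describe the model solutions. For a function \(f(t,x)\)
on the plane, write
\[
 [f]_\xi(t,x)=\sum_{k\in\Gamma}e^{i\xi\cdot(x+k)-i|\xi|^2t}f(t,x+k-2\xi t).
\]

\begin{theorem}\label{thm:exist}
Let \(\xi\in\R^2\) and \(E_0\ge0\). If \(E_0=0\), assume \(\kappa>0\). Then
\eqref{nls} has a smooth solution \(U_{\xi,E_0}\) of mass \(m\), momentum
\(m\xi\) and reduced energy \(E_0\) with the following behaviour.

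\emph{(i)} If \(E_0=0\), it is global in both time directions. There are
\(\la(t)\) and \(\gamma(t)\) such that, as \(t\to+\infty\),
\(U_{\xi,0}-[e^{i\gamma}\la^{-1}Q(\cdot/\la)]_\xi\to0\) in every \(H^k\), and
\[
 \frac L{\la(t)}=2\log\frac t{L^2}+\frac{11}2\log\log t
 +\frac92\log2+\log\frac{c_1\kappa}{4c_0}+o(1).
\]
In particular
\(\|U_{\xi,0}(t)\|_{H^s}\sim\|Q\|_{\dot H^s}(2L^{-1}\log t)^s\) for every
\(s>0\).

\emph{(ii)} If \(E_0>0\), it blows up as \(t\uparrow0\). With
\(\omega=\sqrt{E_0/c_0}\), for every \(k\) and small \(|t|\),
\[
 \Big\|U_{\xi,E_0}-\Big[\frac1{\omega|t|}Q\Big(\frac x{\omega|t|}\Big)
 e^{\frac i{\omega^2|t|}-\frac{i|x|^2}{4|t|}}\Big]_\xi\Big\|_{H^k}
 \le C_ke^{-c/|t|}.
\]
\end{theorem}

The main result says that these solutions are rigid in the energy space.
The symmetries in its statement are constant phases and translations in
space and time.

\begin{theorem}\label{thm:class}
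Let \(u\) be an \(H^1\) solution of \eqref{nls} with \(M(u)=m\).

\emph{(i)} If \(T<\infty\), then \(E_0>0\) and \(u=U_{\xi,E_0}\) up to
symmetries.

\emph{(ii)} Suppose \(\kappa>0\), for instance \(P(u)=0\). There is a
constant \(K_*=K_*(\Gamma,\xi,E_0)\) with the following property. If
\(\liminf_{t\uparrow T}\|\nabla u(t)\|_{L^2}>K_*\), then \(E_0\ge0\) and
\(u=U_{\xi,E_0}\) up to symmetries.

\emph{(iii)} If \(E_0<0\), or if \(E_0=0\) and \(\kappa<0\), then \(u\) is
global and bounded in \(H^1\).
\end{theorem}

The logarithmic rate is also extremal, whatever the energy and momentum.

\begin{theorem}\label{thm:rate}
If \(M(u)=m\) and \(T=\infty\), then
\[
 \liminf_{t\to\infty}\frac{\|\nabla u(t)\|_{L^2}}{\log t}\le\frac{2\sqrt m}L .
\]
If \(M(u)=m\) and \(E_0\le0\), then \(u\) is global, and for \(t\ge3\)
\begin{equation}\label{upper}
 \|\nabla u(t)\|_{L^2}\le\frac{\sqrt m}L
 \Big(2\log t+\frac{11}2\log\log t\Big)+C(u).
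\end{equation}
Both bounds are attained by \(U_{0,0}\), the second up to the value of
\(C(u)\).
\end{theorem}

Two questions are not settled here. We do not know whether a solution can
be unbounded and yet return to a fixed ball of \(H^1\) at arbitrarily late
times. When \(\kappa\le0<E_0\), or \(\kappa=E_0=0\), we do not decide
whether infinite-time concentration occurs, although
Theorem~\ref{thm:rate} limits its speed.

On \(\R^2\), Merle \cite{Me93} proved that finite-time \(H^1\) blow-up at
mass \(m\) is pseudoconformal, and Dodson \cite{Do23} classified the
nonscattering \(L^2\) solutions of this mass. Rapha\"el and Szeftel
\cite{RS11} obtained existence and uniqueness for an inhomogeneous equation
on the plane. These proofs use virial or Morawetz weights on the whole
space. A torus carries no nonconstant convex weight, and emitted waves come
back to the bubble.

Finite-time minimal-mass blow-up on plane domains and on the torus was
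constructed by Burq, G\'erard and Tzvetkov \cite{BGT03}.
Theorem~\ref{thm:exist}(ii) is a version of their result. We include it
because the uniqueness proof uses its estimates. The lower bound
\(\|\nabla u\|_{L^2}\gtrsim(T-t)^{-1}\) is due to Antonini \cite{An02} on
the torus and to Banica \cite{Ba04} on domains. Banica expected this rate
to be exact, and the profile to be the Euclidean one up to an exponentially
small error. Theorem~\ref{thm:class}(i) proves this for flat tori.

Logarithmic concentration caused by interacting tails was discovered by
Martel and Rapha\"el \cite{MR18} for several bubbles in the plane. The
closest work to ours is \cite{Chen}. It proves
Theorem~\ref{thm:exist}(i) for \(\Gamma=L\mathbb Z^2\) and \(\xi=0\), and
global existence for \(E\le0\). Its uniqueness theorem concerns smooth
solutions of zero energy, even in each coordinate, which are assumed to
follow the asymptotic law with quantitative errors at every Sobolev order.
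Theorem~\ref{thm:class}(ii) removes all these assumptions. Unbounded orbits
of the defocusing equation, which arise by a different mechanism, are
constructed in \cite{Chen2}.

\subsection*{The rigidity argument}

A solution with large gradient is a bubble of scale \(\la\) plus a
remainder. The reduced energy is approximately \(c_0\la_t^2\) plus the
energy of the remainder. If \(E_0>0\), waves of very high frequency and
almost no mass could carry a fixed part of it. We exclude this in two steps.

First, a regularized virial identity shows that the mass of the remainder
slows the collapse down, with no error involving its gradient. Truncating a
virial in frequency is a device used in \cite{Do23}. Second, we measure the
energy above a given frequency by comparing \(u(t)\) with \(u(t+\tau)\). The
resulting functional is an analogue of the geometric phase of \cite{AA87},
and it plays the role of the modified energy of \cite{CKSTT}. Its time
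derivative is given by an exact formula, which we estimate by a trilinear
inequality with no loss of derivatives. The angular decomposition behind
that inequality is familiar from the Zakharov system \cite{BHHT,Ki13}. It
follows that the energy cannot move to high frequency before its mass has
stopped the collapse. Once all the energy is known to be in the bubble, the
monotonicity of the speed makes the remainder exponentially small, in the
spirit of \cite{RS11}.

We use symplectic modulation as in \cite{FGJS}, and the deformation
\(Q+a\rho\) of \cite{MR18}. From \cite{Chen} we take the periodized profile,
the terminal data at a prescribed scale, the energies built from powers of
the generator, and the comparison of two solutions at a common scale. No
result of \cite{Chen} is used in the proofs.

Section~\ref{sec:profile} sets up the modulation, and
Section~\ref{sec:terminal} proves Theorem~\ref{thm:exist}. The two steps
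above occupy Sections~\ref{sec:speed} and~\ref{sec:energy}.
Section~\ref{sec:unique} completes the classification.

\section{A twisted periodic profile}\label{sec:profile}

\subsection{Notation and known results}

We replace \(u\) by \(e^{-i\xi\cdot x-i|\xi|^2t}u(t,x+2\xi t)\). The new
function solves the same equation and satisfies
\begin{equation}\label{twist}
 u(x+k)=e^{-i\xi\cdot k}u(x)\quad(k\in\Gamma),\qquad
 M(u)=m,\quad P(u)=0,\quad E(u)=E_0 .
\end{equation}
All function spaces below carry this twisted periodicity. We write
\(\ip fg=\Re\int_\T f\overline g\). At scale \(\la\), set
\[
 \|f\|_k=\|(1-\la^2\Delta)^{k/2}f\|_{L^2},\qquad
 |f|_q=\la^{1-2/q}\|f\|_{L^q},\qquad S(f)=\la^2E(f)+\tfrac12M(f).
\]
These are the \(H^k\) and \(L^q\) norms of \(\la f(\la\,\cdot)\), so the
Sobolev inequalities hold uniformly in \(\la\le1\). Put
\[
 D=L/\la,\qquad R=D^{-1/2}e^{-D}.
\]
The letter \(\varpi\) denotes a quantity \(CD^Ce^{-D}\), where \(C\) may
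change from line to line. Constants depend on \(\Gamma,\xi,E_0\) and on the
number of derivatives. The symbol \(o(1)\) refers to \(\la\to0\).

By \cite{BGT04}, the Cauchy problem is well posed in
\(C_tH^1\cap L^4_tL^\infty_x\), for a time depending only on the \(H^1\)
norm, and higher regularity persists. By \cite[Proposition~2.9]{BGT04},
\(e^{it\Delta}\) maps \(L^2\) functions of frequency about \(N\) into
\(L^4([0,1/N]\times\T)\), uniformly in \(N\). We sum this over
\(N\ge1/\la\) by Littlewood--Paley theory, and use Bernstein's inequality
for lower frequencies. Together with \(W^{3/4,4}\subset L^\infty\), this
gives, for \(|I|\lesssim\la^2\),
\begin{equation}\label{strich}
 \|e^{it\Delta}f\|_{L^4(I\times\T)}\lesssim\|f\|_{1/4},\qquad
 \int_I|e^{it\Delta}f|_\infty^4\,\frac{dt}{\la^2}\lesssim\|f\|_1^4 .
\end{equation}

The following facts about \(Q\) are stated in \cite[Sections~1
and~2.1]{MR18}. Let \(\Lambda Q=Q+y\cdot\nabla Q\), and let \(\rho\) be the
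radial solution of \((-\Delta+1-3Q^2)\rho=|y|^2Q/4\). All derivatives of
\(Q\) and \(\rho\) are bounded by polynomials times \(e^{-|y|}\). Since
\((-\Delta+1-3Q^2)\Lambda Q=-2Q\), we have \(\int\rho Q=c_0\). For
\(|z|\ge1\),
\begin{equation}\label{tail}
 Q(y)Q(y-z)\lesssim\frac{e^{-|z|}}{|z|^{1/2}},\qquad
 \int Q^3(y)Q(y-z)\,dy=c_1\frac{e^{-|z|}}{|z|^{1/2}}\big(1+O(|z|^{-1})\big).
\end{equation}
Finally, for \(Z=Z_1+iZ_2\in H^1(\R^2)\),
\begin{equation}\label{coer}
 \|Z\|_{H^1}^2-\int Q^2(3Z_1^2+Z_2^2)\ge c\|Z\|_{H^1}^2-C\sum_g\ip Zg^2,
\end{equation}
where \(g\) runs over \(Q,\ y_jQ,\ |y|^2Q,\ i\Lambda Q,\ i\partial_jQ,\ i\rho\).

\subsection{The profile and its interactions}

Let \(p=(\gamma,x_0,\la,b,\zeta,a)\), where \(x_0,\zeta\in\R^2\), and where
\(\la\) and \(q=(b,\zeta,a)\) lie in a small fixed neighbourhood of zero.
With \(y=(x-x_0)/\la\) and \(f=Q+a\rho\), define
\[
 \phi(x)=\la^{-1}e^{i\gamma-ib|y|^2/4+i\zeta\cdot y}f(y),\qquad
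 \Phi=\Phi_p=\sum_{k\in\Gamma}e^{i\xi\cdot k}\phi(\cdot+k).
\]
We denote by \(\partial_j\) the eight vector fields
\(\partial_\gamma,\la\partial_{x_0},\la\partial_\la,\partial_b,
\partial_\zeta,\partial_a\), and put \(\Phi_j=\partial_j\Phi\). In this
frame, let
\[
 X=(1+|\zeta|^2,\ 2\zeta,\ -b,\ a-b^2,\ -b\zeta,\ 0),\qquad
 r=iX\Phi-\la^2E'(\Phi).
\]
With \(Y=X-\partial_\gamma\), the definition of \(r\) reads
\begin{equation}\label{Sprime}
 S'(\Phi)=i\sum_jY_j\Phi_j-r,\qquad |Y|\lesssim|q| .
\end{equation}

\begin{lemma}\label{lem:profile}
One has \(\|r\|_0\lesssim R+a^2\), \(\|r\|_k\lesssim\varpi+a^2\) and
\(\|\partial_jr\|_k\lesssim\varpi+|a|\). The quantities \(M(\Phi)\),
\(\la P(\Phi)\) and \(S(\Phi)\) differ respectively from
\begin{equation}\label{single}
 \int f^2,\qquad \zeta\int f^2,\qquad
 \frac m2+O(a^2)+\frac{b^2}8\int|y|^2f^2+\frac{|\zeta|^2}2\int f^2
\end{equation}
by functions which are \(O(\varpi)\) together with their \(q\)-derivatives.
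Here \(O(a^2)\) is a polynomial in \(a\) alone. At \(q=0\),
\[
 M(\Phi)=m+A,\qquad S(\Phi)=\frac m2-\frac{c_1\kappa}2R+O(R/D),
\]
where \(A=A(\la)\) satisfies \(A\gtrsim DR\) if \(\kappa>0\).
\end{lemma}

\begin{proof}
Differentiation on the plane gives
\[
 iX\phi+\la^2(\Delta\phi+|\phi|^2\phi)
 =\la^{-1}e^{i\gamma-ib|y|^2/4+i\zeta\cdot y}
 \big(\Delta f-f+f^3+\tfrac a4|y|^2f\big).
\]
The last bracket equals \(a^2(|y|^2\rho/4+3Q\rho^2+a\rho^3)\). Thus \(r\) is
the periodization of this expression, plus the cubic products of images
whose centres are not all equal. Distinct centres are at rescaled distance
at least \(D\). By the decay of \(Q\) and \(\rho\), such products and their
derivatives contribute \(O(\varpi)\) to every norm and integral in the
statement. The diagonal terms give \eqref{single}. Products of copies of
\(Q\) with two distinct centres are \(O(R)\) in \(L^2\), by \eqref{tail}.
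Those with three distinct centres are smaller, since the distances from a
point to these centres add up to at least \(3D/2\). Products containing
\(a\rho\) are \(O(|a|\varpi)\). This proves the bounds on \(r\).

Let \(q=0\). Unfolding gives
\(A=\sum_{k\ne0}\cos(\xi\cdot k)\int Q(y)Q(y-k/\la)\,dy\). The shortest
vectors contribute \(\kappa\int Q(y)Q(y-De_1)\,dy\), and the others are
longer by a fixed factor. The last integral is \(\gtrsim DR\), as one sees
on the set \(D/4<y_1<3D/4\), \(|y_2|<\sqrt D\). Let \(A'\) be the same sum
with \(Q^3(y)\) in place of \(Q(y)\). By \eqref{tail},
\(A'=c_1\kappa R+O(R/D)\). The equation for \(Q\) gives
\(\|\Phi\|_1^2=2m+A'\). Also \(|\Phi|_4^4=2m+4A'+O(e^{-3D/2})\), because four
centres of which no three coincide split into two pairs of distinct
centres. Hence \(S(\Phi)=m/2-A'/2+O(e^{-3D/2})\).
\end{proof}

\subsection{Modulation}

We next show that every function in \eqref{twist} with a large gradient is
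close to a profile. Introduce the real-linear operators
\[
 \mathcal Vz=\la^2(2|\Phi|^2z+\Phi^2\overline z),\qquad
 Hz=z-\la^2\Delta z-\mathcal Vz+C_1\sum_j\ip z{i\Phi_j}i\Phi_j .
\]
For a large constant \(C_1\),
\begin{equation}\label{Hpos}
 \ip{Hz}z\asymp\|z\|_1^2 .
\end{equation}
To see this, use a quadratic partition of unity which separates
\(|y|<D/4\) from \(|y|>D/8\). It costs \(O(D^{-2})\|z\|_0^2\). On the outer
part \(\mathcal V\) is small. On the inner part \eqref{coer} applies, since
for small \(q\) and \(\la\) the rescaled vectors \(i\Phi_j\) are close to
nonzero multiples of the functions \(g\).

\begin{lemma}\label{lem:static}
If \(K_*\) is large, every \(u\) satisfying \eqref{twist} and
\(\|\nabla u\|_{L^2}\ge K_*\) has a locally unique decomposition
\[
 u=\Phi_p+w,\qquad\ip w{i\Phi_j}=0\quad\text{for all }j,
\]
where \(\la,q,\|w\|_1\to0\) as \(\|\nabla u\|_{L^2}\to\infty\). With
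\(h=\la^2E_0+m/2-S(\Phi)\), one has
\begin{gather}
 |a|\lesssim\|w\|_0^2+\varpi,\qquad
 |\zeta|\lesssim\|w\|_0\|w\|_1+\varpi,\label{az}\\
 2c_0a=-A-\|w\|_0^2+O(a^2+\varpi|q|),\label{mass}\\
 c\|w\|_1^2-\varpi^2\le h\le C\|w\|_1^2+\varpi^2,\label{hsize}\\
 \la^2E_0=c_0b^2-\frac{c_1\kappa}2R+h
 +O\big(R/D+\varpi|b|+b^2\|w\|_1^2+\|w\|_1^4\big).\label{energy}
\end{gather}
In particular,
\begin{equation}\label{apriori}
 c(b^2+\|w\|_1^2)\le\la^2E_0+\tfrac12c_1\kappa R+CR/D .
\end{equation}
Thus \(|b|+\|w\|_1\lesssim\la\) and \(\|\nabla u\|_{L^2}=\sqrt m/\la+O(1)\).
\end{lemma}

\begin{proof}
Take a sequence with \(\|\nabla u_n\|_{L^2}\to\infty\), and rescale it so
that \(\|\nabla u_n\|_{L^2}^2=m\). The tori then expand and the energies tend
to zero. By averaging over translations, we find fundamental domains such
that a neighbourhood of fixed width of the boundary carries \(H^1\) norm
\(o(1)\). Cutting off there gives \(v_n\in H^1(\R^2)\) with
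\(\|v_n\|_{L^2}^2\to m\), \(\|\nabla v_n\|_{L^2}^2\to m\) and \(E(v_n)\to0\).
Such a sequence converges to \(Q\) in \(H^1\), up to phases and translations
\cite{We86,Kw89}. Hence \(u_n\) is close to a profile with \(q=0\).

At \(q=0\), as \(\la\to0\), the rescaled tangents \(\Phi_j\) tend to
\begin{equation}\label{tangents}
 iQ,\quad-\nabla Q,\quad-\Lambda Q,\quad-i|y|^2Q/4,\quad iyQ,\quad\rho .
\end{equation}
We have \(\int Q\Lambda Q=0\), \(\int|y|^2Q\Lambda Q=-8c_0\),
\(\int Q\rho=c_0\) and \(\int y_1Q\partial_1Q=-m/2\). So the matrix
\(\ip{\Phi_l}{i\Phi_j}\) is uniformly invertible, and the implicit function
theorem gives the decomposition.

The constraints include \(\ip w\Phi=0\) and \(\ip w{i\nabla\Phi}=0\). With
\eqref{Sprime}, they give the exact relations
\begin{equation}\label{exact}
 \begin{gathered}
 M(\Phi)=m-\|w\|_0^2,\qquad P(\Phi)=-P(w),\\
 h=-\ip rw+\tfrac12\ip{Hw}w-\la^2\ip{|w|^2w}{\Phi+w/4}.
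 \end{gathered}
\end{equation}
Lemma~\ref{lem:profile} and \eqref{Hpos} now yield
\eqref{az}--\eqref{energy}. Finally, \eqref{apriori} follows from
\(\varpi|b|\le b^2/D+D\varpi^2\).
\end{proof}

We call a solution \emph{modulated} on an interval where
\(\|\nabla u\|_{L^2}\ge K_*\). The constant \(K_*\) will be increased
finitely many times. On such an interval \(p\) is of class \(C^1\). Define
\(ds=dt/\la^2\), and let \(\nu=p_s-X\) in the frame \((\partial_j)\). For
example,
\[
 \la_s/\la=-b+\nu_\la,\qquad b_s=a-b^2+\nu_b .
\]
With \(\mathcal N=\la^2(\overline\Phi w^2+2\Phi|w|^2+|w|^2w)\), the
remainder solves
\begin{equation}\label{weq}
 w_s=i(\la^2\Delta+\mathcal V)w+i\mathcal N+ir-\sum_l\nu_l\Phi_l .
\end{equation}

\begin{lemma}\label{lem:dynamic}
For a modulated solution, \(|\nu|\lesssim\|w\|_0^2+R\) and
\begin{equation}\label{hder}
 |h_s|\lesssim(|q|+|\nu|)(\|w\|_1^2+\varpi^2).
\end{equation}
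If \(\eps_1+i\eps_2=\eps(y)=\la e^{-i\gamma}w(x_0+\la y)\), then
\begin{equation}\label{blaw}
 2c_0(b_s+b^2)=-A-\|w\|_0^2+\int_{|y|<D/2}Q\Lambda Q\,(3\eps_1^2+\eps_2^2)
 +o(\|w\|_0^2)+O(R+\varpi|b|).
\end{equation}
\end{lemma}

\begin{proof}
Apply \(\partial_j\) to \(iX\Phi=\la^2E'(\Phi)+r\). The commutator
\([\partial_j,X]\) is a combination of the \(\partial_l\). Hence
\[
 iX\Phi_j+(\la^2\Delta+\mathcal V)\Phi_j-r_j\in\operatorname{span}_\R\{i\Phi_l\},
\]
where \(r_j=\partial_jr-2r\) for \(\partial_j=\la\partial_\la\), and
\(r_j=\partial_jr\) otherwise. Differentiating \(\ip w{i\Phi_j}=0\)
therefore gives
\begin{equation}\label{system}
 \begin{gathered}
 \sum_l\nu_l\ip{\Phi_l}{i\Phi_j}=\ip r{\Phi_j}+e_j,\\
 e_j=\ip{\mathcal N}{\Phi_j}+\ip w{r_j}+\sum_l\nu_l\ip w{i\partial_l\Phi_j}.
 \end{gathered}
\end{equation}
Since \(|w|_3^3\lesssim\|w\|_0^2\|w\|_1\), we obtain the bound on \(\nu\),
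and \(|e_j|\lesssim\|w\|_0^2+\varpi^2\). By \eqref{tangents}, the row of
\(\la\partial_\la\) reads
\[
 2c_0\nu_b=\int_{|y|<D/2}Q\Lambda Q(3\eps_1^2+\eps_2^2)+o(\|w\|_0^2)+O(R).
\]
Adding \eqref{mass} proves \eqref{blaw}.

The definition of \(h\) and \eqref{exact} give
\(h_s=(\la_s/\la)(2h-\|w\|_0^2)-\ip{S'(\Phi)}{\Phi_s}\). Put
\(\Psi=\sum\nu_l\Phi_l\). By \eqref{Sprime},
\(\Phi_s=i\Phi-iS'(\Phi)-ir+\Psi\), and the first two terms are orthogonal
to \(S'(\Phi)\). Multiplying \eqref{system} by \(\nu_j\) and summing gives
\(\ip r\Psi=-\nu\cdot e\). Using \eqref{Sprime} and \eqref{system} once
more, we find \(\ip{S'(\Phi)}{\Phi_s}=(Y+\nu)\cdot e\). This proves
\eqref{hder}.
\end{proof}

These bounds already settle the regimes where the energy is too small for
rapid concentration.

\begin{corollary}\label{cor:easy}
Theorem~\ref{thm:class}(iii) holds. If \(E_0\le0\), then \(u\) is global and
satisfies \eqref{upper}.
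\end{corollary}

\begin{proof}
In the cases of Theorem~\ref{thm:class}(iii), the right side of
\eqref{apriori} is negative for large \(D\). If \(E_0\le0\), then
\(|b|+|\nu|\lesssim\sqrt R\) at all modulated times. Thus
\(|D_t|\lesssim D^{11/4}e^{-D/2}\), and \(D^{-11/4}e^{D/2}\lesssim1+|t|\).
Taking logarithms gives \eqref{upper}.
\end{proof}

We shall also need space-time bounds. Put \(\mu=\|w\|_0+e^{-D/2}\). Then
\begin{equation}\label{mu}
 \mu\lesssim\la,\qquad|\zeta|+|a|+|\nu|\lesssim\la\mu,\qquad
 |\la_s/\la|\lesssim\la,\qquad|D_s|\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:unit}
On a modulated interval \(I\) of bounded \(s\)-length,
\(\sup_I\mu\lesssim\inf_I\mu\) and
\[
 \Big(\int_I|w|_\infty^4\,ds\Big)^{1/4}\lesssim\sup_I\|w\|_1+\varpi,\qquad
 \|w\|_{L^4(I\times\T)}\lesssim\mu^{3/4}\la^{1/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{weq}, \(g=iw_s+\la^2\Delta w\) satisfies
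\(\|g\|_j\lesssim(1+|w|_\infty^2)\|w\|_j+\varpi\) for \(j=0,1\). The second
estimate in \eqref{strich}, the smallness of \(\|w\|_1\) and a continuity
argument give the \(L^\infty\) bound. Gronwall's lemma in \(L^2\), in both
time directions, gives the comparison for \(\mu\). Then
\(\int_I\|g\|_{1/4}\,ds\lesssim\mu^{3/4}\la^{1/4}\) by interpolation, and
\eqref{strich} gives the last bound.
\end{proof}

\section{The terminal construction}\label{sec:terminal}

In this section \((\xi,E_0)\) is as in Theorem~\ref{thm:exist}. Put
\(B=\la\sqrt{E_0}+\sqrt R\). By \eqref{apriori}, \(|b|+\|w\|_1\lesssim B\),
so \(|\zeta|+|a|+|\nu|=o(B)\). We call a modulated solution \emph{outgoing}
where \(b\ge cB\), for some fixed \(c>0\). Then \(D_s\asymp Db\), so we may
use \(D\) as the time variable.

By \eqref{hsize} and \eqref{hder}, an outgoing solution satisfies
\(|h_D|\lesssim D^{-1}(|h|+\varpi^2)\). Integrating backwards gives
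\begin{equation}\label{back}
 \|w(D)\|_1\lesssim(D'/D)^C\|w(D')\|_1+\varpi(D)\qquad(D\le D').
\end{equation}

For higher norms and for differences, we use
\(W=e^{-i\gamma}w(x_0+\cdot)\). In its equation, \(\Phi\), \(H\), \(r\) and
\(\mathcal N\) are evaluated at \(\gamma=0\), \(x_0=0\). The finite-rank
part of \(H\) vanishes on \(W\), so
\begin{equation}\label{Weq}
 \begin{gathered}
 W_s=\mathcal AW+i\mathcal N+ir-\sum_l\nu_l\Phi_l,\\
 \mathcal A=-iH-i(\gamma_s-1)+(x_0)_s\cdot\nabla .
 \end{gathered}
\end{equation}

\begin{lemma}\label{lem:linear}
Let \(k=2n+1\), and let \(z_s=\mathcal Az+g\) along an outgoing solution,
with \(z\in C_sH^k\) and \(g\in L^1_sH^k\). Then
\(\mathcal X=\ip{H(iH)^nz}{(iH)^nz}^{1/2}\) is comparable to \(\|z\|_k\), and
\(|\mathcal X_s|\lesssim b\mathcal X+\|g\|_k\) in the integrated sense.
\end{lemma}

\begin{proof}
The operator \(H-(1-\la^2\Delta)\) is bounded in every norm
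\(\|\cdot\|_j\). With \eqref{Hpos}, this gives
\(\|Hz\|_j\asymp\|z\|_{j+2}\) for \(j\ge-1\), and hence the comparison. The
term \(-iH\) does not contribute to \(\mathcal X_s\), since it commutes with
\((iH)^n\) and \(\ip{Hv}{iHv}=0\). The operator \(H_s\) has order two and
size \(O(b)\). The coefficients \(\gamma_s-1\) and \((x_0)_s/\la\) are
\(O(b)\). They multiply the skew-adjoint operators \(i\) and \(\la\nabla\),
whose commutators with \(H\) are bounded. This proves the inequality for
smooth data. The general case follows by approximation in the linear
equation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let \(D_n\to\infty\). At scale \(D_n\), Lemma~\ref{lem:profile} lets us
solve \(M(\Phi)=m\), \(P(\Phi)=0\) for \((a,\zeta)=O(\varpi)\), as
continuous functions of \(b\). Then
\[
 \la^2E(\Phi)=c_0b^2-\tfrac12c_1\kappa R+O(R/D+\varpi|b|).
\]
So there is \(b\asymp B\) with \(E(\Phi)=E_0\). Let \(u_n\) be the solution
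with this terminal value, and follow it backwards.

As long as \(u_n\) is outgoing, \eqref{back} gives \(\|w\|_1\lesssim\varpi\).
By \eqref{energy},
\begin{equation}\label{bvalue}
 c_0b^2=\tfrac12c_1\kappa R\,(1+O(D^{-1}))\ \ \text{if }E_0=0,\qquad
 c_0b^2=\la^2E_0+O(\varpi)\ \ \text{if }E_0>0 .
\end{equation}
This improves the assumption \(b\ge cB\) if \(c\) is small and \(D\) is
large. Hence \(u_n\) stays outgoing down to a scale \(D_0\) independent of
\(n\).

Since \(\int\varpi\,ds\lesssim\int\varpi B^{-1}dD\lesssim1\),
Lemma~\ref{lem:unit} gives
\begin{equation}\label{inf}
 \int(|w|_\infty+|w|_\infty^2)\,ds\lesssim1 .
\end{equation}
The forcing in \eqref{Weq} has norm
\(\lesssim(|w|_\infty+|w|_\infty^2)\|w\|_k+\varpi\), by the tame product
estimate. Lemma~\ref{lem:linear} and Gronwall's lemma give
\(\|w\|_k\lesssim D^Ce^{-D/2}\) for every \(k\). Interpolating with the
\(H^1\) bound, we obtain
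\begin{equation}\label{high}
 \|w\|_k\lesssim e^{-7D/8}\qquad\text{for every }k,
\end{equation}
uniformly in \(n\).

Normalize \(t=0\), \(\gamma=0\) and \(x_0=0\) at the scale \(D_0\). A
subsequence of \(u_n(0)\) converges in every \(H^k\). On each bounded range
of \(D\), the elapsed times and all Sobolev norms are bounded. By
continuous dependence, the limit is a smooth solution \(U\) which satisfies
\eqref{twist}. It is outgoing for all \(D\ge D_0\), with
\(\|w\|_1\lesssim\varpi\), \eqref{bvalue} and \eqref{high}.

We have \(\la_t=-b/\la+O(\varpi)\), \((x_0)_t=O(\varpi)\) and
\(\gamma_t=\la^{-2}+O(\varpi)\). If \(E_0=0\), put
\(\alpha=c_1\kappa/(4c_0)\). Integration of \eqref{bvalue} gives
\[
 t=\sqrt{2/\alpha}\,L^2D^{-11/4}e^{D/2}(1+O(D^{-1})),
\]
which inverts to the stated law. The parameters \(q\), and the distance from
\(x_0\) to its limit, are exponentially small in \(D\). After a translation,
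this proves the convergence in (i). The \(H^s\) asymptotics follow from
Parseval's formula, since the Fourier sums of the profile are Riemann sums
for \(\|Q\|_{\dot H^s}^2\). Corollary~\ref{cor:easy} gives global existence.

If \(E_0>0\), then \(\la_t=-\omega+O(\varpi)\), so \(T<\infty\). After
applying the symmetries, \(T=0\), and \(\la-\omega|t|\), \(b-\omega\la\),
\(\gamma-1/(\omega^2|t|)\) and \(x_0\) are all \(O(\varpi)\). This proves
(ii).
\end{proof}

\section{A monotone speed}\label{sec:speed}

We now consider arbitrary modulated solutions. The quadratic form in
\eqref{blaw} has no evident sign. We correct \(b\) by a virial of the
remainder, regularized so that all errors are measured in \(L^2\).

\begin{lemma}\label{lem:virial}
There is a \(C^1\) function \(\mathcal M=O(\|w\|_0^2)\) such that
\(\beta_0=(b-\mathcal M)/\la\) satisfies
\begin{equation}\label{virial}
 \la(\beta_0)_s\le-c\|w\|_0^2-\frac A{2c_0}+CR+\varpi|b| .
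\end{equation}
\end{lemma}

\begin{proof}
We choose \(K\) large, then \(\eta\) small, then \(K_*\) large. In this
proof, norms are \(L^2\) norms in the variable \(y\). Let
\(0\le\vartheta\le1\) be a radial, compactly supported cutoff with
\(\vartheta=1\) for \(|y|\le1/\eta\), and
\(|y|^j|\nabla^j\vartheta|\lesssim\eta\) for \(j=1,2,3\). A fixed function
of \(\eta\log(\eta|y|)\) will do. Put
\[
 \begin{gathered}
 \mathcal I=(1-\Delta_y/K^2)^{-1/2},\qquad z=\mathcal I\eps,\qquad
 Z=\vartheta z,\\
 \mathcal D=\vartheta^2y\cdot\nabla+\tfrac12\operatorname{div}(\vartheta^2y),
 \qquad 4c_0\mathcal M=\ip{-i\mathcal Dz}z .
 \end{gathered}
\]
Then \(\|z\|\le\|\eps\|\) and \(\|\nabla z\|\le K\|\eps\|\). We write
\(\mathrm{Err}\) for any quantity bounded by
\[
 C(K^{-1}+\eta K^2+o(1))\|\eps\|^2+CK^{-1}\|\nabla Z\|^2+o(R),
\]
with \(C\) independent of \(K\) and \(\eta\). Note that
\(\|\vartheta\nabla z\|^2=\|\nabla Z\|^2+\mathrm{Err}\).

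The convolution kernel of \(\mathcal I\) is \(Ke^{-K|y|}/(2\pi|y|)\). For a
Lipschitz multiplier \(g\), scalar or real-linear, this gives
\begin{equation}\label{comm}
 \|[\mathcal I,g]\|\lesssim K^{-1}\|\nabla g\|_{L^\infty},\qquad
 \|[\nabla\mathcal I,g]\|\lesssim\|\nabla g\|_{L^\infty}.
\end{equation}
Also \(\|(1-\mathcal I)g\|\le K^{-1}\|\nabla\mathcal Ig\|\) for
\(g\in L^2\), by Parseval's formula. Applying this to \(\vartheta\eps\) and
using \eqref{comm}, we obtain
\begin{equation}\label{close}
 \|\vartheta\eps-Z\|\lesssim K^{-1}(\|\vartheta\nabla z\|+\|\eps\|).
\end{equation}

On the physical torus, \(4c_0\mathcal M=\ip{\mathcal Bw}w\). Here
\(\mathcal B=-i\mathcal I\mathcal D\mathcal I\) is self-adjoint, depends on
\((\la,x_0)\), and gains one derivative. By \eqref{mu}, \(\mathcal B_s\) has
norm \(o(1)\) on \(L^2\). The last three terms of \eqref{weq} also
contribute \(\mathrm{Err}\) to \(\mathcal M_s\), since
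\(|\mathcal N|_{4/3}\lesssim\|w\|_0\|w\|_1\) and
\(|\mathcal Bw|_4\lesssim_{K,\eta}\|w\|_0\). Hence
\[
 2c_0\mathcal M_s=\ip{\mathcal Dz}{-\Delta z-\mathcal Vz}
 -\ip{\mathcal Dz}{[\mathcal I,\mathcal V]\eps}+\mathrm{Err}.
\]
For \(g=\vartheta y_j\), we have
\(g[\mathcal I,\mathcal V]=[\mathcal I,g\mathcal V]-[\mathcal I,g]\mathcal V\),
and \(g\), \(\mathcal V\), \(g\mathcal V\) are uniformly Lipschitz. So the
commutator term is
\(O(K^{-1}\|\eps\|(\|\vartheta\nabla z\|+\|\eps\|))=\mathrm{Err}\). We
integrate by parts in the first term, using
\(\nabla(\vartheta^2y)=\vartheta^2\mathrm{Id}+O(\eta)\), and get
\[
 2c_0\mathcal M_s=\|\nabla Z\|^2+\int Q\,(y\cdot\nabla Q)(3Z_1^2+Z_2^2)
 +\mathrm{Err}.
\]
By \eqref{close}, we may replace \(\eps\) by \(Z\) in the integral in
\eqref{blaw}, at the cost of \(\mathrm{Err}\). Therefore
\begin{align*}
 -2c_0\big((b-\mathcal M)_s+b^2\big)
 ={}&A+\|\eps\|^2+\|\nabla Z\|^2-\int Q^2(3Z_1^2+Z_2^2)\\
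 &+\mathrm{Err}+O(R+\varpi|b|).
\end{align*}
The squared pairings of \(Z\) in \eqref{coer} are \(\mathrm{Err}\), by
\eqref{close} and the constraints on \(w\). Since \(\|Z\|\le\|\eps\|\),
\eqref{coer} bounds the three quadratic terms from below by
\(c(\|\eps\|^2+\|\nabla Z\|^2)+\mathrm{Err}\). The error is absorbed by our
choice of constants. Finally,
\(\la(\beta_0)_s=(b-\mathcal M)_s+b^2+O(\la(\|w\|_0^2+R))\).
\end{proof}

The interaction term in \eqref{virial} is harmless if it has the right
sign, or if it is integrable. These two cases lead to the same conclusion.

\begin{proposition}\label{prop:speed}
Let \(u\) be modulated on \([t_0,T)\). Assume either that \(\kappa>0\), or
that \(\la\to0\) as \(t\uparrow T\) and, for some \(\delta>0\),
\begin{equation}\label{hyp}
 \int_{t_0}^T(1+|t|)\,e^{-(1-\delta)D}\,dt<\infty .
\end{equation}
Then \(s\to\infty\) and \(\la\to0\) as \(t\uparrow T\). Moreover, there is a
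function \(\beta=b/\la+o(1)\) such that
\begin{equation}\label{speed}
 \beta>0,\qquad\la\beta_s\le-c\mu^2,\qquad
 \int^\infty|\la_s/\la+\la\beta|\,ds<\infty .
\end{equation}
Under \eqref{hyp}, one can take \(\beta=\beta_0+\varrho\), where
\(\varrho(t)=\int_t^TD^{C_2}e^{-D}\,dt'\) and \(C_2\) is a large constant.
\end{proposition}

\begin{proof}
If \(T=\infty\), clearly \(s\to\infty\). If \(T<\infty\), then \(\la\to0\),
and \(s\to\infty\) by \eqref{mu}. Under \eqref{hyp}, the stated choice of
\(\beta\) gives \(\la\beta_s\le-c\mu^2\), by \eqref{virial}. If \(\kappa>0\),
take instead \(\beta=(1+e^{-D/2})\beta_0\). Differentiating the prefactor
adds to \(\la\beta_s\) the term
\(-\frac12De^{-D/2}b^2+o(\|w\|_0^2+R)\). This absorbs
\(\varpi|b|\le e^{-D/2}b^2+e^{D/2}\varpi^2\). Since \(A\gtrsim DR\), we again
have \(\la\beta_s\le-c\mu^2\).

In both cases \(\beta\) is bounded, so \(\int\mu^2\la^{-1}ds<\infty\). As
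\(\mu^2\ge e^{-D}\) and \(|D_s|\lesssim1\), it follows that \(\la\to0\). We
also have
\begin{equation}\label{lam}
 \la_s/\la=-\la\beta_0+O(\mu^2).
\end{equation}
If \(\beta\le0\) at some time, then \(\beta_0\le0\) from then on. By
\eqref{lam}, \(\log\la\) would be bounded below, which is false. Hence
\(\beta>0\).

It remains to prove that \(\la(\beta-\beta_0)\) is integrable in \(s\). In
the case \(\kappa>0\), it is positive and equal to
\(e^{-D/2}(D_s/D+O(\mu^2))\), which suffices. Under \eqref{hyp}, put
\(\bar\la(t)=\sup_{t'\ge t}\la(t')\). By \eqref{lam},
\(\la_t\le\varrho+C\mu^2/\la\). The integral of the right side over
\([t,T)\) is \(o(\bar\la(t))\), by \eqref{hyp} and
\(\int\mu^2\la^{-1}ds<\infty\). Thus \(\bar\la\le(1+o(1))\la\), and
\[
 \int\la\varrho\,ds=\int\frac\varrho\la\,dt
 \lesssim\int(1+|t'|)\,D^{C_2+1}e^{-D}\,dt'<\infty .\qedhere
\]
\end{proof}

\section{No loss of energy to high frequencies}\label{sec:energy}

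Let \(u\) be as in Proposition~\ref{prop:speed}, and let
\(\beta_\infty=\lim\beta\). By \eqref{speed}, there is a decreasing function
\(\ell\) with
\begin{equation}\label{ell}
 \ell_s/\ell=-\la\beta,\qquad\ell/\la\to1 .
\end{equation}
By \eqref{energy}, \(E_\infty=E_0-c_0\beta_\infty^2\) is nonnegative. It is
the limiting energy of the remainder. This section proves that it vanishes.

\begin{proposition}\label{prop:noloss}
One has \(E_0=c_0\beta_\infty^2\). In particular, \(T<\infty\) if \(E_0>0\).
\end{proposition}

\subsection{A trilinear estimate}

We begin with the interaction of three free waves with the bubble. It is
essential that the bound involves only \(L^2\) norms, since the frequency of
the remainder is not controlled by any function of \(\la\).

\begin{lemma}\label{lem:tri}
Let \(\Phi\) be a profile of scale \(\la\), let \(I\) be an interval with
\(|I|\lesssim\la^2\), and let \(v_j=e^{it\Delta}f_j\). If \(f_1\) has
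frequencies at least \(K/\la\), where \(K\ge1\), then
\[
 \Big|\int_I\int_\T\overline{e^{it/\la^2}\Phi}\;v_1v_2\overline{v_3}\,dx\,dt\Big|
 \lesssim(\la^{1/2}+K^{-1/4})\prod_{j=1}^3\|f_j\|_0 .
\]
\end{lemma}

\begin{proof}
We first prove a discrete inequality. Let \(\Gamma^*\) be the dual lattice,
and let \(a_1,a_2,a_3\ge0\) be unit vectors in \(\ell^2(\la\Gamma^*)\). We
claim that, for \(K\ge0\),
\begin{equation}\label{discrete}
 \la\sum_{\max(|n_1|,|n_2|)\ge K}
 \frac{a_1(n_1)a_2(n_2)a_3(n_1+n_2)}{1+|n_1\cdot n_2|}
 \lesssim\la^{1/2}+(1+K)^{-1/4}.
\end{equation}
A rectangle with sides \(d,d'\) contains \(O(\la^{-2}(\la+d)(\la+d'))\)
lattice points. Suppose that, in some set of pairs, the value of
\(n_1+n_2\) confines \(n_2\) to such a rectangle. By Cauchy--Schwarz,
\(\la\sum a_1a_2a_3\) over this set is then at most
\(C(\la+d)^{1/2}(\la+d')^{1/2}\) times the product of the three norms.

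By symmetry, assume \(|n_2|\le|n_1|\). The pairs with \(|n_1|\le8\)
contribute \(O(1)\), and they are absent if \(K>8\). For dyadic \(N_1\ge8\)
and \(1\le\Theta\lesssim N_1^2\), consider the pairs with
\(|n_1|\asymp N_1\) and \(1+|n_1\cdot n_2|\asymp\Theta\).

If \(|n_2|<1\), then \(|(n_1+n_2)\cdot n_2|\lesssim\Theta\), so we may take
\(d=C\Theta/N_1\) and \(d'=C\). If \(|n_2|\ge N_2\ge1\), then \(n_1\) and
\(n_2\) are orthogonal up to an angle \(O(\varphi)\), where
\(\varphi=\min(1,\Theta/(N_1N_2))\). Split the \(n_1\) into double sectors
of aperture \(\varphi\). If \(n_1\) lies in the sector of direction \(e\),
then \(n_2\) lies in a sector of aperture \(O(\varphi)\) around \(e^\perp\).
These sectors have bounded overlap, so Cauchy--Schwarz sums over \(e\) with
no loss. Within one pair of sectors,
\[
 |n_2\cdot e|\lesssim|n_2|\varphi,\qquad
 |n_2\cdot e^\perp-(n_1+n_2)\cdot e^\perp|\lesssim N_1\varphi\le\Theta/N_2 .
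\]
For the dyadic blocks \(|n_2|\asymp N_2<\Theta/\la\), this gives
\(d\lesssim\Theta/N_1\) and \(d'\lesssim\Theta/N_2\). We treat all
\(|n_2|\ge\Theta/\la\) as a single block, for which \(d,d'\lesssim\la\). The
total contribution of \((N_1,\Theta)\) is therefore at most
\[
 \frac C\Theta\Big[\Big(\la+\frac\Theta{N_1}\Big)^{1/2}
 \Big(1+\sum_{N_2\ge1}\Big(\frac\Theta{N_2}\Big)^{1/2}\Big)+\la\Big]
 \lesssim\Big(\frac\la\Theta\Big)^{1/2}+N_1^{-1/2}.
\]
The second term sums to \(O((1+K)^{-1/4})\). So does the first when
\(\Theta\gtrsim N_1^2\). When \(\Theta\ll N_1^2\), we have
\(|n_1+n_2|\asymp N_1\). The bound then carries the norms of the dyadic
pieces of \(a_1\) and \(a_3\), and the first term sums to \(O(\la^{1/2})\) by
Cauchy--Schwarz. This proves \eqref{discrete}.

Now rescale the integral, and expand \(\Phi=\sum c(n_0)e^{in_0\cdot y}\).
Since \(\Phi\) is the periodization of a Schwartz function,
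\(\sum(1+|n_0|)^3|c(n_0)|\lesssim1\). Write the frequencies of
\(v_1,v_2,v_3\) as \(n_0+n_1\), \(n_0+n_2\), \(n_0+n_1+n_2\), with
\(n_1,n_2\in\la\Gamma^*\). The time frequency of the product is
\(2n_1\cdot n_2-|n_0|^2-1\), so the time integral is
\(O((1+|n_0|)^2(1+|n_1\cdot n_2|)^{-1})\). Normalizing the three Fourier
series produces the factor \(\la\). For \(|n_0|\le K/2\), apply
\eqref{discrete} with \(K/2\). For \(|n_0|>K/2\), apply it with \(K=0\) and
use the decay of \(c\).
\end{proof}

\subsection{The energy above a given frequency}

Fix \(\tau>0\), and put \(\sigma(t)=\tau/\la(t)^2\). At times where
\(\sigma\le1\), \eqref{mu} shows that \(t+\tau<T\). Define
\[
 u_1=u(t),\qquad u_2=e^{-i\sigma(t)}u(t+\tau),\qquad v=u_2-u_1,
\]
\[
 \tau F(t)=2E_0\tau+m\sigma(t)+\Im\int\overline{u_1}u_2
 -\frac12\int_t^{t+\tau}\|u\|_{L^4}^4\,dt' .
\]
The next lemma shows that \(F/2\) behaves like the energy at frequencies
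above \(\tau^{-1/2}\).

\begin{lemma}\label{lem:F}
For fixed \(t\), \(F(t)\to0\) as \(\tau\to0\). If \(\sigma\le1\), then
\begin{gather}
 \|v\|_{-1}\lesssim\sigma\la,\qquad\|v\|_0\lesssim\sqrt\tau,\qquad
 \|v\|_1\lesssim\la,\label{vsize}\\
 F=2(E_0-c_0b^2/\la^2)+O\big(\la+\sqrt\sigma+\|w\|_0/\sqrt\tau\big),\label{Fvalue}\\
 \tau F_t=-\Re\int\overline{u_1}\,v^2\overline v-\frac12\int|v|^4
 +\frac{\sigma_t}2\int|v|^2 .\label{Fder}
\end{gather}
\end{lemma}

\begin{proof}
The equation gives
\[
 \frac d{dt}\Im\int\overline{u_1}u_2
 =\int\Re(\overline{u_1}u_2)\big(|u_2|^2-|u_1|^2-\sigma_t\big).
\]
Substitute \(2\Re(\overline{u_1}u_2)=|u_1|^2+|u_2|^2-|v|^2\) and use
conservation of mass. This yields
\(2\tau F_t=-\int|v|^2(|u_2|^2-|u_1|^2-\sigma_t)\), which is \eqref{Fder}.

Now freeze \(\la=\la(t)\) and \(\Phi_0=\Phi_{p(t)}\). On an interval \(I\) of
bounded \(s\)-length starting at \(t\), put \(\varsigma=(t'-t)/\la^2\). By
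\eqref{mu}, \(|p_s-\partial_\gamma|\lesssim|\la_s/\la|+\la\mu\). Hence
\begin{equation}\label{drift}
 \|\Phi_{p(t')}-e^{i\varsigma}\Phi_0\|_1
 \lesssim\la\mu+\int_I|\la_s/\la|\,ds\lesssim\la .
\end{equation}
The function \(\tilde u(\varsigma)=e^{-i\varsigma}u(t')\) solves
\(i\tilde u_\varsigma=S'(\tilde u)\). By \eqref{drift},
\(\tilde w=\tilde u-\Phi_0\) satisfies \(\|\tilde w\|_1\lesssim\la\). By
\eqref{Sprime}, \(\|S'(\Phi_0)\|_0\lesssim\la\). Thus
\(\|\tilde u_\varsigma\|_{-1}\lesssim\la\), and interpolation gives
\eqref{vsize}. The same argument gives
\(\|\tilde w\|_0\le\|w(t)\|_0+C\sqrt\tau\) for \(0\le\varsigma\le\sigma\).

Since
\(\ip{S'(\tilde u)}{\tilde u}=2\la^2E_0+m-\frac12\la^2\|\tilde u\|_{L^4}^4\),
the definition of \(F\) is equivalent to
\[
 \tau F=\int_0^\sigma\ip{S'(\tilde u)}{\tilde u-\tilde u(0)}\,d\varsigma
 =\int_0^\sigma\ip{S'(\tilde u)}{\tilde w}\,d\varsigma-\ip{iv}{w(t)} .
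\]
The first expression and the continuity of \(u\) in \(H^1\) show that
\(F\to0\) as \(\tau\to0\). Expanding at \(\Phi_0\), we find
\begin{align*}
 \ip{S'(\tilde u)}{\tilde w}&=\|\tilde w\|_1^2+O(\la\|\tilde w\|_0),\\
 \la^2E_0+\tfrac12m=S(\tilde u)
 &=S(\Phi_0)+\tfrac12\|\tilde w\|_1^2+O(\la\|\tilde w\|_0).
\end{align*}
Also \(S(\Phi_0)=m/2+c_0b^2+O(\la^4)\), by Lemma~\ref{lem:profile}.
Inserting these in the second expression proves \eqref{Fvalue}.
\end{proof}

We now estimate the flux of energy through the frequency \(\tau^{-1/2}\).

\begin{lemma}\label{lem:flux}
Let \(I\) be an interval of \(s\)-length at most one on which
\(\sigma\le1\), and put \(\theta=\la^{1/2}+\sigma^{1/16}\). The oscillation
of \(F\) on \(I\) is at most
\[
 C\theta\Big(\sqrt\tau+\tau^{1/8}\mu^{3/4}+\int_I|\la_s/\la|\,ds\Big).
\]
\end{lemma}

\begin{proof}
The function \(v\) solves
\[
 iv_s+\la^2\Delta v=g:=-\la^2(|u_2|^2u_2-|u_1|^2u_1)+\sigma_su_2,
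\]
where \(|\sigma_s|\lesssim\sigma\la\le\sqrt\tau\). Lemma~\ref{lem:unit},
\eqref{vsize} and \eqref{drift} give
\(\int_I\|g\|_0\,ds\lesssim\sqrt\tau\) and
\(\int_I\|g\|_1\,ds\lesssim\la\). By \eqref{strich},
\(\|v\|_{L^4(I\times\T)}\lesssim\tau^{3/8}\la^{1/4}\).

We integrate \eqref{Fder} over a subinterval of \(I\). Its last two terms
contribute \(O(\tau^{3/2}\la+\tau\sigma\int_I|\la_s/\la|\,ds)\). In the first
term, replace \(u_1\) by \(e^{i\varsigma}\Phi_0\). By Lemma~\ref{lem:unit},
\eqref{drift} and H\"older's inequality, the error is at most
\[
 C\Big(\mu^{3/4}\la^{1/4}+\int_I|\la_s/\la|\,ds\Big)\tau^{9/8}\la^{3/4}.
\]
Split \(v=v_{\rm lo}+v_{\rm hi}\) at the frequency \(K/\la\), where
\(K=\sigma^{-1/4}\) is evaluated at the start of \(I\). By Duhamel's
formula, \(v\) is a superposition of free waves cut off to subintervals,
whose \(L^2\) norms have total size \(O(\sqrt\tau)\). So
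Lemma~\ref{lem:tri} bounds the contribution of
\((v_{\rm hi}v+v_{\rm lo}v_{\rm hi})\overline v\) by \(C\theta\tau^{3/2}\).
For the remaining term, Bernstein's inequality and \eqref{vsize} give
\[
 |v_{\rm lo}|_4^2\|v\|_0\lesssim K^3\|v\|_{-1}^2\sqrt\tau
 \lesssim\sigma^{1/4}\tau^{3/2}.
\]
Divide by \(\tau\), and note that \(\la+\sigma+\tau^{1/8}\lesssim\theta\).
\end{proof}

\subsection{The limiting energy of the remainder}

\begin{proof}[Proof of Proposition~\ref{prop:noloss}]
Suppose that \(E_\infty>0\). We choose \(\sigma_*\) small, then \(t_1\)
close to \(T\), then \(\tau\) small. The constants below do not depend on
these choices. By Lemma~\ref{lem:F}, we may assume
\(F(t_1)\le E_\infty/4\) and \(\sigma(t_1)<\sigma_*\). Let \(t_*>t_1\) be the
first time at which \(\sigma=\sigma_*\). Let \(J=[t_1,t_2]\) be the largest
interval with \(t_2\le t_*\) on which \(F\le E_\infty\). The main term in
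\eqref{Fvalue} tends to \(2E_\infty\). Therefore
\begin{equation}\label{lower}
 \mu\ge\|w\|_0\gtrsim\sqrt\tau\qquad\text{on }J .
\end{equation}

Put \(\theta_*=\la(t_1)^{1/2}+\sigma_*^{1/16}\), so that
\(\theta\lesssim\theta_*\) on \(J\). Cut \(J\) into intervals of
\(s\)-length one and at most one shorter interval. By Lemma~\ref{lem:flux}
and \eqref{lower}, the oscillation of \(F\) on \(J\) is at most
\begin{equation}\label{osc}
 C\theta_*+C\int_J\theta\big(\tau^{1/8}\mu^{3/4}+|\la_s/\la|\big)\,ds .
\end{equation}
The function \(G=\ell\beta+\sqrt\tau\) satisfies \(G_s\le-c\mu^2\), by
\eqref{speed} and \eqref{ell}. Young's inequality gives
\(\tau^{1/8}\mu^{3/4}\le G+\tau^{1/3}\mu^2G^{-5/3}\). Where
\(\ell\beta\le\sqrt\tau\), the second term dominates the first, by
\eqref{lower}. Hence, on all of \(J\),
\[
 \tau^{1/8}\mu^{3/4}\lesssim\la\beta+\tau^{1/3}|G_s|G^{-5/3}.
\]
The last term has integral at most \(3/2\), because \(G\) is decreasing and
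\(G\ge\sqrt\tau\). By \eqref{speed}, \(|\la_s/\la|\) is bounded by
\(\la\beta\) plus an integrable function. Finally, by \eqref{ell},
\[
 \int_J\theta\la\beta\,ds\lesssim\int_{\ell(t_2)}^{\ell(t_1)}
 \big(\ell^{1/2}+(\tau/\ell^2)^{1/16}\big)\frac{d\ell}\ell\lesssim\theta_* .
\]
So \eqref{osc} is \(O(\theta_*)\). Thus \(F\le E_\infty/2\) on \(J\), and
\(t_2=t_*\).

On \([t_1,t_*]\), \eqref{speed}, \eqref{ell} and \eqref{lower} now give
\[
 (\beta^2)_s\le-c\tau\beta/\la\le-c'(\tau/\ell^2)_s .
\]
Integrating and letting \(\tau\to0\), we obtain
\(\beta(t_1)^2-\beta_\infty^2\gtrsim\sigma_*\). This is false when \(t_1\) is
close to \(T\), so \(E_\infty=0\).

If \(E_0>0\), then \(\beta_\infty>0\). Since
\(\ell_t=-\beta\ell/\la\to-\beta_\infty\) and \(\ell>0\), we have
\(T<\infty\).
\end{proof}

\section{Uniqueness and classification}\label{sec:unique}

\subsection{Comparison at a common scale}

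We first identify the outgoing solutions whose remainder decays
exponentially. Only one of the two solutions being compared has to be
smooth.

\begin{proposition}\label{prop:unique}
Let \((\xi,E_0)\) be as in Theorem~\ref{thm:exist}. Suppose that \(u\) is
outgoing near \(T\), with \(\la\to0\) and \(\|w\|_1\lesssim e^{-D/4}\). Then
\(u=U_{\xi,E_0}\) up to symmetries.
\end{proposition}

\begin{proof}
Letting \(D'\to\infty\) in \eqref{back} gives \(\|w\|_1\lesssim\varpi\), so
\eqref{inf} holds for \(u\). We give the index \(1\) to \(U_{\xi,E_0}\) and
the index \(2\) to \(u\), and evaluate both at the same large \(D\). Let
\(\delta\) denote the difference of corresponding quantities, and put
\(d=W_2-W_1\).

The right sides of \eqref{exact}, with the momentum multiplied by \(\la\),
are Lipschitz in \((q,W)\) with constant \(\varpi\). Subtracting these
relations and using \eqref{single} and \(b_1,b_2\asymp B\), we get
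\[
 |\delta a|+|\delta\zeta|+B|\delta b|\lesssim\varpi(\|d\|_1+|\delta q|).
\]
Since \(\varpi=o(B)\), this gives
\(|\delta q|\lesssim\varpi B^{-1}\|d\|_1\). By Lemma~\ref{lem:profile} and
\eqref{system}, \(r\) and \(\nu\) are also Lipschitz with constant
\(\varpi\), so \(\|\delta r\|_1+|\delta\nu|\lesssim\varpi\|d\|_1\).

Let \(\mathcal F_j\) be the right side of \eqref{Weq} for solution \(j\), and
let \(\chi_j=b_j-\nu_{\la,j}\asymp B\). In the time \(s\) of the second
solution,
\[
 d_s=\mathcal F_2-\mathcal F_1+(1-\chi_2/\chi_1)\mathcal F_1
 =:\mathcal A_2d+g .
\]
By \eqref{high}, \(\|\mathcal F_1\|_1\lesssim e^{-7D/8}\). Also
\(|1-\chi_2/\chi_1|\lesssim\varpi B^{-2}\|d\|_1\lesssim D^C\|d\|_1\). The term
\((\mathcal A_2-\mathcal A_1)W_1\) has norm
\(O((|\delta q|+|\delta\nu|)\|W_1\|_3)\). Writing \(W_2=W_1+d\) in the
nonlinearity gives
\[
 \|\delta\mathcal N\|_1\lesssim
 \big(\|W_1\|_3+|W_2|_\infty+|W_2|_\infty^2\big)\|d\|_1+\varpi|\delta q| .
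\]
Since \(b_2\gtrsim\sqrt R\), these bounds add up to
\(\|g\|_1\lesssim(b_2+|W_2|_\infty+|W_2|_\infty^2)\|d\|_1\). Now
Lemma~\ref{lem:linear} with \(k=1\), together with \eqref{inf}, yields
\[
 \|d(D)\|_1\lesssim(D'/D)^C\|d(D')\|_1\qquad(D\le D').
\]
The right side tends to zero as \(D'\to\infty\). Hence \(d=0\) and
\(\delta q=0\). At their respective crossings of the scale \(D\), the two
solutions differ only by a phase and a translation. Uniqueness for the
Cauchy problem concludes the proof.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Part (iii) is in Corollary~\ref{cor:easy}.

For (i), let \(T<\infty\). Then \(\la\to0\) and \eqref{hyp} holds. Also
\(E_0>0\), by Corollary~\ref{cor:easy}. Take \(\beta=\beta_0+\varrho\) in
Proposition~\ref{prop:speed}. By \eqref{ell},
\(D(t')\ge(1-o(1))D(t)\) for \(t'\ge t\), so \(\varrho\lesssim e^{-D/2}\).
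Since \(\beta\) decreases, Proposition~\ref{prop:noloss} gives
\(\beta\ge\sqrt{E_0/c_0}\). Thus \(u\) is outgoing near \(T\), and
\[
 c_0b^2\ge\la^2E_0-Ce^{-D/2}-C\la\|w\|_0^2 .
\]
On the other hand, \eqref{hsize} and \eqref{energy} give
\(\la^2E_0\ge c_0b^2+c\|w\|_1^2-\varpi\). Hence
\(\|w\|_1^2\lesssim e^{-D/2}\), and Proposition~\ref{prop:unique} applies.

For (ii), we may assume \(T=\infty\), by (i). Proposition~\ref{prop:speed}
gives \(\la\to0\). Corollary~\ref{cor:easy} excludes \(E_0<0\), and
Proposition~\ref{prop:noloss} excludes \(E_0>0\). So \(E_0=0\), and
\(b^2+\|w\|_1^2\lesssim R\) by \eqref{apriori}. Since \(A\gtrsim DR\),
\eqref{blaw} gives \(b_s\le-cDR\). Thus \(b\) decreases to zero. Integrating
over a unit interval shows that \(b\gtrsim DR\gg|\nu|\), so
\(D_s\asymp Db\). It follows that \((b^2)_D\le-cR\), and integration up to
\(D=\infty\) gives \(b^2\gtrsim R\). Therefore \(u\) is outgoing, and
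Proposition~\ref{prop:unique} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
The case \(E_0\le0\) is Corollary~\ref{cor:easy}. Let \(E_0>0\) and
\(T=\infty\), and suppose that the lower limit exceeds \(2\sqrt m/L\). Then
\(D\ge(2+c)\log t\) for some \(c>0\) and all large \(t\), so \eqref{hyp}
holds. Proposition~\ref{prop:noloss} gives \(T<\infty\), a contradiction.
Finally, \(U_{0,0}\) attains both bounds, by Theorem~\ref{thm:exist}(i) and
the relation \(\|\nabla u\|_{L^2}=\sqrt m/\la+O(1)\).
\end{proof}

\end{document}
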